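\documentclass[12pt]{article}
\usepackage{amssymb,amsmath}

\def\be{\begin{equation}}
\def\ee{\end{equation}}
\def\pt{\partial}
\def\eps{\varepsilon}
\def\id{\mathrm{id}}
\def\dd{\mathrm{d}}
\def\dist{\mathrm{dist}}
\def\sg{\nabla^{\perp}}
\def\tO{\widetilde O}
\def\Z{\mathbb{Z}}
\def\calS{{\cal S}}
\def\calK{{\cal K}}

\begin{document}

\title{Stability islands and non-ergodicity in stadium billiards with continuous curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the billiard in a convex domain with two parallel flat sides facing each other. The boundary is
piecewise $C^\infty$ and its curvature is continuous. We prove that such a billiard is never ergodic, whatever
the length of the flat sides and the shape of the caps. No symmetry or genericity is assumed. If at least one
cap has contact of finite order with the flat channel, then for every small $\eps$ at least
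$\mathrm{const}/\eps$ stable periodic trajectories cross the channel at an angle of order $\eps$ to the normal.
For cubic contact their stability islands fill a fraction of the corresponding layer of the phase space that is
bounded away from zero as $\eps\to0$. If both contacts have infinite order, invariant tori divide this layer
into many invariant domains. The proof rests on an asymptotic formula for the jump of an adiabatic invariant at
an end of the channel.
\end{abstract}

\section{Introduction}\label{intro}

Billiards in convex domains give basic examples of both regular and chaotic Hamiltonian motion. If the boundary
is smooth enough and has positive curvature, there are caustics near it, and the billiard is not ergodic
\cite{Laz}. The billiard in the stadium, which is bounded by two semicircles and two parallel segments, is
ergodic \cite{Bun}. The curvature of the stadium jumps at four points, and one may ask whether these jumps can
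be smoothed out without losing ergodicity. According to \cite{BG18}, the problem of smoothing the stadium was
raised soon after 1974 by Alekseev, Anosov, Arnold, Katok, Moser and others. Caustics do not decide it, because
a convex billiard has none if its curvature vanishes somewhere \cite{Mat}.

Consider a trajectory that meets the flat sides at a small angle, of order $\eps$, to the normal. The particle
oscillates fast across the channel formed by these sides, and drifts slowly along it. The action of the
transverse oscillations is an adiabatic invariant (see, e.g., \cite{GN}). Beyond an end of the channel the table
narrows, and conservation of the action forces the particle to turn back. If the curvature is continuous, the
turn takes many reflections. In the adiabatic approximation the slow motion is therefore periodic. The small
parameter here belongs to the trajectory; the table is fixed.

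At the ends of the channel some higher derivative of the boundary is, in general, discontinuous. Each passage
through an end then changes the adiabatic invariant by a small amount, which depends on the phase of the fast
oscillations. The question is whether these changes can accumulate along almost all trajectories.

We show that they cannot. Every stadium with a piecewise $C^\infty$ boundary and continuous curvature has
infinitely many disjoint invariant open sets in its phase space. If at least one end of the channel has finite
order of contact, these sets are stability islands around elliptic periodic trajectories. Otherwise they are
layers between invariant tori. Thus no smoothing of the stadium in this class is ergodic.

The closest earlier results are those of Bunimovich and Grigo \cite{BG18}; see also \cite{BG10,Teti}. In
\cite{BG18} the two caps are equal, symmetric, and obtained from a semicircle by changing it near its endpoints.
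When the changed arcs are short, elliptic trajectories are found for small lengths $L$ of the channel (under
monotonicity and non-degeneracy conditions), and for $L$ in a periodic sequence of intervals. For a certain
$C^5$-open set of caps a nonlinearly stable trajectory is found for all $L\ge0$. The authors of \cite{BG18} expect
elliptic trajectories for piecewise smooth convex $C^2$ tables in general, but their theorems leave open whether
other caps or other lengths can give an ergodic billiard. We treat all piecewise $C^\infty$ caps and all $L>0$,
obtain infinitely many invariant domains, and estimate their measure. Ergodic convex tables without flat sides
were recently found in \cite{FH}; they have corners.

The idea of the proof comes from the work of Neishtadt, Sim\'o, Treschev and Vasiliev \cite{NSTV} on separatrix
crossings in slow-fast systems, which extends \cite{NST}. There the return map is composed of jumps of the
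adiabatic invariant and of large phase increments. After rescaling it depends on phases that wind around a
torus. Stable fixed points appear again and again during this winding, and the many small islands add up to a
sizable measure. (Islands at arbitrarily high energies in a model of Fermi acceleration were obtained in a
related way in \cite{DS}.) We use this scheme with the ends of the channel in place of the separatrix. Two
things have to be added. One is the formula for the jump, which involves Bernoulli polynomials. The other is a
replacement for the generality conditions of \cite{NSTV}, which provide a dense winding and a non-zero twist. We
prove that every winding, dense or closed, meets the set of phases for which the Kolmogorov--Arnold--Moser (KAM)
theory gives an island.

\section{Formulation of the results}\label{results}

A particle moves with unit speed in a bounded convex planar domain and is reflected elastically from the
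boundary. The phase space is three-dimensional, and the flow preserves the Liouville volume. We make two
assumptions.

A) The boundary is a $C^2$ curve made of finitely many arcs, each of class $C^\infty$ up to its endpoints.

B) The boundary contains two opposite sides of a rectangle.

Take the longest such rectangle between these two parallel lines and call it the channel. After a similarity
it is $[0,L]\times[0,1]$, $L>0$, with the horizontal sides on the boundary. We mark its right and left ends by
$+$ and $-$.

Near a given end let $x$ be the horizontal coordinate measured outwards from this end, and let $y$ be the height.
The walls are $y=g_0(x)$ and $y=1-g_1(x)$. The functions $g_j$ are convex, of class $C^2$, vanish for $x\le0$,
and are $C^\infty$ for $x\ge0$. The sum $V=g_0+g_1$ is positive for $x>0$. The {\it order} $\beta$ of the end is
the order of vanishing of $V$ as $x\to0^+$. By A), $\beta\in\{3,4,\dots\}$ or $\beta=\infty$. If $\beta<\infty$,
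then
\be
g_j(x)=a_jx^\beta+O(x^{\beta+1})\quad (x\ge0),\qquad a_j\ge0,\qquad a=a_0+a_1>0. \label{walls}
\ee
If $\beta=\infty$, both $g_j$ are $C^\infty$ across $x=0$. Put $\beta_*=\min(\beta_+,\beta_-)$. The typical case
is $\beta_*=3$. It means that the curvature has a non-zero one-sided derivative at one of the corners of the
channel.

For a particle in the channel, the {\it slope} $v$ is the tangent of the angle between its trajectory and the
vertical. Let $\Pi_\eps$ be the set of phase points over the channel with $\eps<|v|<2\eps$. The volume of
$\Pi_\eps$ is of order $\eps$.

\medskip
{\bf Theorem.} Let A) and B) hold. For every sufficiently small $\eps>0$ the phase space contains more than
$C_1^{-1}/\eps$ disjoint invariant domains whose parts over the channel lie in $\Pi_\eps$. In each of these parts
$|v|$ varies by less than $C_2\eps^2$. Moreover:

a) If $\beta_*<\infty$, each domain is bounded by an invariant torus and contains an elliptic, orbitally
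Lyapunov stable periodic trajectory. Its part in $\Pi_\eps$ has volume greater than
$C_3^{-1}\eps^{(\beta_*+1)/2}$.

b) If $\beta_*=\infty$, each domain is bounded by two invariant tori. Its part in $\Pi_\eps$ has volume greater
than $C_3^{-1}\eps^2$.

\medskip
{\bf Corollary.} A billiard satisfying A) and B) is not ergodic and has no dense phase trajectory. If
$\beta_*<\infty$, it has infinitely many stable periodic trajectories. If $\beta_*=3$, their islands occupy more
than a fraction $C_4^{-1}$ of $\Pi_\eps$ for all small $\eps$.

\medskip
The positive constants $C_i$, and the constants $c,C$ below, do not depend on $\eps$. Sections
\ref{approx}--\ref{returnmap} give the asymptotic form of the return map. Its stable points are found in Sections
\ref{solutions} and \ref{islands}, and are counted in Section \ref{distrib}.

\medskip
{\bf Remark.} In A) one cannot replace $C^2$ by $C^{1,1}$, as the classical stadium shows. We do not consider
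arcs of finite smoothness or the case $L=0$, both of which are allowed in \cite{BG18}. In case b) we do not claim
that elliptic trajectories exist.

\section{Improved adiabatic approximation near an end}\label{approx}

In this section and the next one we fix an end, of order $\beta$, and extend $g_0,g_1$ by zero to all $x<0$.

\subsection{The reflection maps}

Number the reflections of a nearly vertical trajectory so that the even ones are at the lower wall. Consider the
straight line along which the particle arrives at the $n$-th reflection. Let $p_n$ be the $x$-component of the
velocity on this line. Let $x_n$ be the abscissa at which the line meets $y=0$ for even $n$, and $y=1$ for odd $n$.
The signed slope $v$ and the function $h$ are defined by
$$
v=\frac{p}{\sqrt{1-p^2}}=\frac{\dd h}{\dd p},\qquad h=1-\sqrt{1-p^2}=1-\frac1{\sqrt{1+v^2}}.
$$
Then $(x_{n+1},p_{n+1})=T_j(x_n,p_n)$ with $j=n\bmod2$, where $T_j:(x,p)\mapsto(\bar x,\bar p)$ is given by
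\be
\begin{gathered}
x=\xi+g_j(\xi)v,\qquad \bar x=\xi+(1-g_j(\xi))\bar v,\\
\arcsin\bar p=\arcsin p-2\arctan g_j'(\xi).
\end{gathered}\label{refl}
\ee
Here $\xi$ is the abscissa of the reflection point; it has the same sign as $x$. The maps $T_j$ preserve
$\dd x\wedge\dd p$, the usual area form on the space of lines. For $x\le0$ they coincide with the free flight
$D(x,p)=(x+v,p)$, which is the time one map of the Hamiltonian $h$. We write $\sg H=(\pt_pH,-\pt_xH)$ for the
Hamiltonian vector field, and use the same notation for other canonical pairs.

We shall approximate $T_1\circ T_0$ by a Hamiltonian flow. The Hamiltonian is the improved adiabatic invariant.

\subsection{An end of finite order}\label{finite}

Let $\beta<\infty$. Extend $g_j$ from $x\ge0$ to a $C^\infty$ function near $0$, and let $\hat T_j$ be the smooth
area-preserving map (\ref{refl}) for this extension. Thus $T_j=\hat T_j$ for $x\ge0$. Denote by $O_l$ any smooth
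function of $(x,p)$ vanishing at the origin to order at least $l$. By (\ref{walls}) and (\ref{refl}),
\be
\hat T_j=D\circ\bigl(\id+\sg(2a_jx^\beta)+O_\beta\bigr). \label{kick}
\ee

The map $\hat T=\hat T_1\circ\hat T_0$ has the unipotent linear part $(x+2p,p)$. Hence there is a smooth
Hamiltonian $H_0=p^2/2+O_3$ whose time 2 map has the same Taylor series at the origin as $\hat T$. This is the
formal interpolation of Takens \cite{Tak}. Indeed, $\hat T$ acts unipotently on jets of functions of each order,
so its logarithm is a well-defined formal vector field. The formal flow of this field has coefficients polynomial
in time. It preserves area at integer times, and hence at all times. So the field has a formal Hamiltonian, which
is the Taylor series of a smooth function by Borel's lemma.

The jets of order $\beta-2$ of $\hat T$ and $D^2$ coincide. Therefore $H_0=h+W+O_{\beta+1}$, where $W$ is a
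homogeneous polynomial of degree $\beta$. Compute the terms of degree $\beta-1$ in $D^{-2}\circ\hat T$ in two
ways, from the flow and from (\ref{kick}). This gives
$$
\int_0^2W(x+sp,p)\,\dd s=2a_0x^\beta+2a_1(x+p)^\beta,
$$
and this equation determines $W$ uniquely. Let $B$ be the Bernoulli polynomial of degree $\beta$. It is monic,
and
$$
\int_z^{z+1}\!B(s)\,\dd s=z^\beta,\quad B(z+1)-B(z)=\beta z^{\beta-1},\quad B(1-z)=(-1)^\beta B(z).
$$
Put $H_1=H_0\circ\hat T_0^{-1}$. Then for $j=0,1$
\be
\begin{gathered}
H_j=h+p^\beta\Lambda_j(x/p)+O_{\beta+1},\\
\Lambda_j(z)=2^\beta\Bigl[a_jB\Bigl(\frac z2\Bigr)+a_{1-j}B\Bigl(\frac{z+1}2\Bigr)\Bigr].
\end{gathered}\label{Hj}
\ee
For $j=0$ this follows from the first identity for $B$. For $j=1$ it follows from the second one, since
(\ref{kick}) gives $\Lambda_1(z+1)=\Lambda_0(z)+2\beta a_0z^{\beta-1}$.

Let $b$ be the 1-periodic function equal to $B$ on $[0,1]$, and put
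\be
G(s)=2^\beta\Bigl[a_0\,b\Bigl(\frac s2\Bigr)+a_1\,b\Bigl(\frac{s+1}2\Bigr)\Bigr]. \label{G}
\ee
The function $G$ is 2-periodic and of class $C^{\beta-2}$. Between consecutive integers it is a polynomial with
leading term $as^\beta$. Moreover,
\be
G(-s)=(-1)^\beta G(s),\qquad \Lambda_j(z)=G(z-n)\quad(0\le z\le1,\ \ j=n\bmod2). \label{Gprop}
\ee

Define $J_j>0$ by $H_j=1-(1+J_j^2)^{-1/2}$. To describe the flow of $H_0$, substitute $x=\rho^2X$, $p=\rho^\beta P$.
By (\ref{Hj}) and the inequality $\beta>2$, the function $\rho^{-2\beta}H_0$ is smooth in $(X,P,\rho)$ and equals
$P^2/2+aX^\beta$ at $\rho=0$. It generates the flow in the time multiplied by $\rho^{\beta-2}$. Each positive
level line of $P^2/2+aX^\beta$ enters the half-plane $X>0$ and leaves it transversally, and has no critical
points. Take $\rho=J^{1/\beta}$. We find that the trajectory $J_0=J$ goes from the half-line $\{x=0,\,p>0\}$ to the
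half-line $\{x=0,\,p<0\}$ in time $2N(J)$, where
\be
N(J)=J^{2/\beta-1}\nu(J^{1/\beta}),\qquad \nu\in C^\infty,\qquad \nu(0)>0. \label{Nfin}
\ee

Let $\tau_0$ be the time of motion from the first half-line, and let $\Omega$ be the region
$$
\eps/2\le J_0\le3\eps,\qquad -5\le\tau_0\le2N(J_0)+5 .
$$
The same substitution with $\rho=\eps^{1/\beta}$ shows that $x=O(\eps^{2/\beta})$ and $p=O(\eps)$ in $\Omega$. It
also shows that each derivative of the change $(x,p)\mapsto(\tau_0,J_0)$, and of its inverse, is bounded by a power of
$1/\eps$. A function with zero Taylor series is $O(\eps^\infty)$ in $\Omega$, that is, $O(\eps^m)$ for every $m$,
and so are its derivatives. Hence
\be
\hat T^{\,i}:(\tau_0,J_0)\mapsto(\tau_0+2i,J_0)+O(\eps^\infty) \label{iter}
\ee
with all derivatives for $i=1$. By the chain rule the same is true for $i\le C/\eps$, as long as the orbit stays
in $\Omega$.

Put $\tau_1=\tau_0\circ\hat T_0^{-1}+1$. We need $\tau_j$ and $J_j$ at points with $x=O(\eps)$. There $|p|$ is of
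order $\eps$, so that $z=x/v$ is bounded. Let $\calS$ stand for any function of $(z,v)$ that is smooth up to
$v=0$. A function $O_l$ has the form $v^l\calS$. So the flow of $H_0$ is $\dot z=1+v^{\beta-2}\calS$,
$\dot v=v^{\beta-1}\calS$, and each $\hat T_j$ has the form
\be
(z,v)\mapsto(z+1+v^{\beta-2}\calS,\ v+v^{\beta-1}\calS). \label{step}
\ee
Together with (\ref{Hj}) this gives
\be
\begin{gathered}
J_j=|v|\bigl(1+v^{\beta-2}\Lambda_j(z)+v^{\beta-1}\calS\bigr),\\
\tau_j=z+v^{\beta-2}\calS\quad(v>0),\qquad \tau_j=2N(J_j)+z+v^{\beta-2}\calS\quad(v<0).
\end{gathered}\label{sector}
\ee

\subsection{An end of infinite order}\label{infinite}

Let $\beta=\infty$. Now $T=T_1\circ T_0$ is smooth, but its Taylor series carries no information about the walls.
We use instead the usual step-by-step interpolation of a map close to the identity (cf. \cite{N84,BeGi}). Write
$f=\tO(\eps^m)$ if $f$ and each of its derivatives are $O(\eps^{m-\delta})$ for every $\delta>0$. The derivatives
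are taken in $x$ and $P=p/\eps$, or in the other indicated variables.

The Landau--Kolmogorov inequality on a half-line states that
$$
\sup|f^{(i)}|\le C_{i,l}\,(\sup|f|)^{1-i/l}\,(\sup|f^{(l)}|)^{i/l},\qquad 0<i<l .
$$
Apply it, with $l$ large, to $g_j$ on the half-line where $V\le10\eps^2$. We get $g_j=\tO(\eps^2)$ there. Put
$U=V/\eps^2=\tO(1)$. We work in the domain $U\le10$, $|P|\le10$, and shrink these two bounds slightly at each of
the finitely many steps below. By (\ref{refl}),
$$
T=\id+2\eps\,(P,-U')+\tO(\eps^2).
$$

For each $m\ge2$ there is a Hamiltonian $H=P^2/2+U+\tO(\eps)$, whose time $2\eps$ map $\Phi$ satisfies
\be
T=\Phi\circ(\id+Y),\quad Y=\tO(\eps^m);\qquad H=h/\eps^2,\ \ Y=0\quad\mbox{for } x\le-C\eps. \label{interp}
\ee
For $m=2$ take $H=h/\eps^2+U$. Suppose that (\ref{interp}) holds for some $m$, with $Y=(Y_1,Y_2)$. Since $\id+Y$
preserves area, $\mathrm{div}\,Y=-\det Y'=\tO(\eps^{2m})$. So the function $R=-\int_{-\infty}^xY_2\,\dd x$
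satisfies $\sg R=Y+\tO(\eps^{2m})$. The time one map of $2\eps H+R$ equals
$\Phi\circ(\id+\sg R)+\tO(\eps^{m+1})$. Hence $H+R/(2\eps)$ satisfies (\ref{interp}) with $m+1$ in place of $m$
and a larger $C$.

Fix $m$ and consider the level lines $H=e$, $1/4\le e\le3$, in the half-plane $x\ge-1$. It is useful to consider
at the same time the level lines of $H^\lambda=(1-\lambda)(P^2/2+U)+\lambda H$, $0\le\lambda\le1$. For $e$ near a
given $e_0$, cut the level line at the abscissa $x^0$ where $U=e_0/2$. On the two arcs with $x\le x^0$ we have
$|\pt_PH^\lambda|\ge c$. On the arc with $x\ge x^0$ we have $\pt_xH^\lambda\ge c$, because $U'\ge U/x$ by
convexity. The times of motion along these arcs are $\int\dd x/|\pt_PH^\lambda|$ and $\int\dd P/\pt_xH^\lambda$;
they are bounded. Implicit differentiation shows that they are $\tO(1)$ as functions of $e$ and of the limits of
integration, and that their derivatives in $\lambda$ are $\tO(\eps)$. We draw two conclusions.

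First, the time $S(x,P)$ of motion under $H$ from the half-line $\{x=-1,\,P>0\}$ is $\tO(1)$. The change
$(x,P)\mapsto(S,H)$ has Jacobian 1, so its inverse is $\tO(1)$ too. By (\ref{interp}), for $i\le C/\eps$ and as long
as $x\ge-1$,
\be
T^i:(S,H)\mapsto(S+2i\eps,H)+\tO(\eps^{m-1}). \label{iterflat}
\ee

Second, let $v>0$ and $e=h(v)/\eps^2$. Define $N(v)$, which now depends on $\eps$ and $m$, by writing the total time of
motion along $H=e$ as $2\eps(N(v)+1/v)$. In the region $-1\le x\le-C\eps$ of free flight we then have
\be
\frac S\eps=\frac{x+1}{v}\quad(v>0),\qquad \frac S\eps=2N(|v|)+\frac{x-1}{v}\quad(v<0). \label{Sfree}
\ee
Comparison of $\lambda=1$ with $\lambda=0$ gives, in the variable $e$,
$$
2\eps N=\Theta(e)+\tO(\eps),\qquad \Theta=\tO(1),
$$
$$
\Theta(e)=2\int_0^{\phi(e)}\frac{\dd x}{\sqrt{2(e-U(x))}}=\sqrt{2e}\int_0^1\frac{\phi'(es)\,\dd s}{\sqrt{1-s}} .
$$
Here $\phi$ is the inverse function of $U$ on $x\ge0$. It is concave, and $\phi(3)\to0$ as $\eps\to0$. In the
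first integral $U(x)\le ex/\phi(e)$, so $\Theta\le C\phi(e)=o(1)$. The second integral does not increase with $e$,
so $\Theta'\le\Theta/(2e)$. Therefore, uniformly for $\eps\le v\le2\eps$,
\be
N=o(\eps^{-1}),\qquad N'\le o(\eps^{-2}),\qquad N^{(l)}=O(\eps^{-1-l-\delta})\quad(l\ge1,\ \delta>0).
\label{Nprop}
\ee
The second estimate is one-sided. By (\ref{Nfin}), the estimates (\ref{Nprop}) hold for an end of finite order as
well.

\section{Description of the passage through an end}\label{passage}

Let the particle approach the end with slope $v$, $\eps\le v\le2\eps$. Before and after the passage through the
region $x>0$ we have, respectively,
$$
x_n=(n-t)v,\qquad x_n=-(n-\bar t\,)\bar v,\qquad \bar v>0.
$$
These formulas define the entry time $t$, the exit time $\bar t$ and the new slope $\bar v$. Time is measured here in
reflections. The value $t\bmod2$ determines the height of the particle at $x=0$, and whether it moves up or down. So
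$(t\bmod 2,\,v)$ are coordinates on the Poincar\'e section $x=0$. Since $\dd x\wedge\dd p=-\dd t\wedge\dd h$ both
before and after the passage, the map $(t,v)\mapsto(\bar t,\bar v)$ preserves $\dd t\wedge\dd h$.

We write $f=O_*(\eps^m)$ if $\pt_t^i(\eps^2\pt_v)^lf=O(\eps^m)$ for all $i,l\ge0$, uniformly in $(t,v)$. The symbol
$o_*$ is defined in the same way.

Let $\beta<\infty$ and fix $d>0$. We claim that on the set where
\be
\dist(t,\Z)\ge d,\qquad \dist(t+2N(v),\Z)\ge d \label{away}
\ee
the passage map is smooth for small $\eps$, and
\be
\begin{aligned}
\bar t&=t+2N(v)+o_*(\eps^{\beta-3}),\\
\bar v&=v-v^{\beta-1}\bigl[G(t+2N(v))-G(-t)\bigr]+o_*(\eps^{\beta-1}).
\end{aligned}\label{jump}
\ee

Let $n_1$ be the least integer greater than $t$. It is the first $n$ with $x_n>0$. Let $n_2$ be the first $n>n_1$
with $x_n\le0$. From $n_1$ to $n_2$ the motion is given by the maps $\hat T_j$. By (\ref{iter}) and the definitions
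of $J_1,\tau_1$, the quantities
$$
J_j(x_n,p_n),\qquad n-\tau_j(x_n,p_n),\qquad j=n\bmod2,
$$
are conserved up to $O(\eps^\infty)$. By (\ref{sector}), $x<0$ when $2N+1\le\tau_0\le2N+5$. So $n_2$ exists and is
reached before the orbit leaves $\Omega$. One step changes $x$ by $O(\eps)$; hence (\ref{step}) and (\ref{sector})
apply at the steps $n_2-1$ and $n_2$. Since $x$ goes there from a positive to a non-positive value, (\ref{step})
shows that the slope is negative and that
\be
0\le n_2-\bar t\le1+o(1). \label{n2}
\ee

Denote by $J,\tau$ the values of $J_j,\tau_j$ at the step $n_2$. For the moment keep $n_1,n_2$ fixed when
differentiating. Use (\ref{sector}) at the step $n_1$, where $z=n_1-t\in(0,1)$. By (\ref{Gprop}),
$$
J=v+v^{\beta-1}G(-t)+O_*(\eps^\beta),\qquad \tau=n_2-t+O_*(\eps^{\beta-2}).
$$
By (\ref{Nfin}), $N(J)-N(v)=O_*(\eps^{\beta-3+2/\beta})$. Hence
$$
\zeta:=\tau-2N(J)=n_2-t-2N(v)+o_*(\eps^{\beta-3}).
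$$
Now solve (\ref{sector}) at the step $n_2$ for $z=n_2-\bar t$ and the slope $-\bar v$. The inverse function theorem,
applied near $v=0$, gives
$$
n_2-\bar t=\zeta+J^{\beta-2}\calS,\qquad \bar v=J-(-1)^\beta J^{\beta-1}\Lambda_j(\zeta)+J^\beta\calS,
$$
where the functions $\calS$ are now smooth in $(\zeta,J)$ up to $J=0$. The first relation yields the first formula
(\ref{jump}). Together with (\ref{away}) and (\ref{n2}) it shows that $n_2$ is the least integer greater than
$t+2N(v)$, and that $d/2<\zeta<1-d/2$. So $n_1$ and $n_2$ are locally constant, and keeping them fixed was
legitimate. Finally, $(-1)^\beta\Lambda_j(\zeta)=G(n_2-\zeta)$ by (\ref{Gprop}). This yields the second formula
(\ref{jump}).

Let $\beta=\infty$. Apply (\ref{iterflat}) between two even steps in the region of free flight, one before and one
after the passage. Conservation of $H$ gives $\bar v-v=\tO(\eps^m)$. Then (\ref{Sfree}) gives
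$\bar t-t-2N(v)=\tO(\eps^{m-2})$. Thus for all $t$
\be
\bar t=t+2N(v)+o_*(\eps^{m-3}),\qquad \bar v=v+o_*(\eps^{m-1}). \label{nojump}
\ee
In what follows we take $m=\beta_*$ if $\beta_*<\infty$, and $m=3$ otherwise.

\section{The return map}\label{returnmap}

A particle that leaves one end at time $\bar t$ enters the other end at time $\bar t+L/\bar v$. In the adiabatic
approximation the half-period of the slow motion is therefore
$$
u(v)=L/v+N_+(v)+N_-(v).
$$
A value $v_r$ is called {\it resonant} if $u(v_r)$ is an even integer. By (\ref{Nprop}), $u'\le-c\eps^{-2}$. So there
is a constant $A$ such that every subinterval of $[\eps,2\eps]$ of length $A\eps^2$ contains a resonant value.

The first two estimates (\ref{Nprop}) imply that $\int_\eps^{2\eps}|N_\pm'|\,\dd v=o(\eps^{-1})$. By Chebyshev's
inequality we can choose $\eta=\eta(\eps)\to0$, $\eta\ge\sqrt\eps$, so that
\be
|N_+'(v)|+|N_-'(v)|\le\eta\,\eps^{-2} \label{regular}
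\ee
for all $v\in[\eps,2\eps]$ outside a set of measure $o(\eps)$.

An end is called {\it leading} if its order is finite and equals $\beta_*$. A resonant value
$v_r\in[1.1\eps,1.9\eps]$ is called {\it admissible} if the following two conditions hold:

1) $|N_+'(v_r)|+|N_-'(v_r)|\le2\eta\,\eps^{-2}$;

2) $\dist(N(v_r),\Z)\ge1/4$ for a non-leading end of finite order, if there is one.

Near an admissible value introduce, on the section at the end $\pm$, the variables
\be
\sigma=t+N_\pm(v_r)\ \bmod2,\qquad w=-\frac{L\,(h(v)-h(v_r))}{\kappa\,v_r^3}. \label{vars}
\ee
Here $\kappa=v_r^{(\beta_*-3)/2}$ if $\beta_*<\infty$, and $\kappa=1$ otherwise. Let $M_\pm$ take an entry into the end
$\pm$ to the next entry into the opposite end. These maps preserve $\dd\sigma\wedge\dd w$. The return map is
$M=M_-\circ M_+$.

The numbers $N_\pm(v_r)\bmod2$ for the leading ends form the {\it phase vector}. If $\beta_*<\infty$, it is a point
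of a torus $\mathbb{T}$ of dimension one or two. For $\psi\in\mathbb{T}$ put
\be
F_\pm(\sigma)=L\bigl[G_\pm(\psi_\pm+\sigma)-G_\pm(\psi_\pm-\sigma)\bigr] \label{F}
\ee
for a leading end, and $F_\pm=0$ for a non-leading end. Let $\Delta(\psi)$ be the rectangle given by $|w|<1/4$,
$|\sigma|<1/5$, and $|\sigma|<\dist(\psi_\pm,\Z)$ for the leading ends.

Consider any sequence of admissible values with $\eps\to0$, whose phase vectors tend to a point $\psi$ without integer
components. Along this sequence the maps $M_\pm:(\sigma,w)\mapsto(\bar\sigma,\bar w)$ have the form
\be
\bar w=w+\kappa\,(F_\pm(\sigma)+o(1)),\qquad \bar\sigma=\sigma+\kappa\,(\bar w+o(1)). \label{half}
\ee
Here $o(1)$ tends to zero with all derivatives on compact subsets of $\Delta(\psi)$. If $\beta_*=\infty$, there is no
phase vector, and (\ref{half}) holds with $F_\pm=0$ for all $\sigma$ and $|w|\le1$.

To check this, note that (\ref{vars}) gives $v-v_r=-\kappa v_r^2L^{-1}(w+o(1))$. So differentiation in $w$ costs no
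more than $\eps^2\pt_v$. By condition 1) and the last estimate (\ref{Nprop}), we have, with all derivatives,
\be
N_\pm(v)=N_\pm(v_r)+o(\kappa),\qquad L/v=L/v_r+\kappa\,(w+o(1)). \label{lin}
\ee
Hence $-t=N_\pm(v_r)-\sigma$ and $t+2N_\pm(v)=N_\pm(v_r)+\sigma+o(1)$ modulo 2. Thus (\ref{away}) holds at each end of
finite order. Now (\ref{jump}) and (\ref{nojump}) give
$$
\bar v-v=-\kappa^2v_r^2L^{-1}(F_\pm(\sigma)+o(1)).
$$
Since $\dd h/\dd v=v_r(1+o(1))$, this is the first formula (\ref{half}). Next,
$$
\bar\sigma=\bar t+L/\bar v+N_\mp(v_r)=\sigma+u(v_r)+\kappa\,(\bar w+o(1)).
$$
Since $u(v_r)$ is even, this is the second formula.

\section{Linearly stable solutions}\label{solutions}

In this section $\beta_*<\infty$.

\subsection{Conditions for linear stability}

On $\Delta(\psi)$ the functions (\ref{F}) are odd polynomials,
$$
F_\pm(\sigma)=k_\pm\sigma+\gamma_\pm\sigma^3+\dots,\qquad k_\pm=2LG_\pm'(\psi_\pm),\qquad
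\gamma_\pm=\frac L3G_\pm'''(\psi_\pm).
$$
For a non-leading end $k_\pm=\gamma_\pm=0$.

If $\beta_*\ge4$, then $\kappa\to0$, and (\ref{half}) gives
\be
M=\id+\kappa\,(\sg K+o(1)),\qquad K=w^2-\int_0^\sigma(F_++F_-)\,\dd\sigma . \label{K}
\ee
The origin is a non-degenerate centre of $K$ if $k_++k_-<0$.

If $\beta_*=3$, then $\kappa=1$, and $M$ tends to $M^0=M_-^0\circ M_+^0$, where
\be
M_\pm^0:\quad \bar w=w+k_\pm\sigma+\gamma_\pm\sigma^3,\qquad \bar\sigma=\sigma+\bar w . \label{M0}
\ee
For a leading end $\gamma=2La>0$. Put $q_\pm=k_\pm+2$. The linear part of $M^0$ at the origin has trace
$q_+q_--2$. So the origin is elliptic if $0<q_+q_-<4$.

\subsection{Existence of suitable phases on every winding}\label{existence}

Let $\omega$ be the vector whose components are the positive numbers $\nu_\pm(0)$ from (\ref{Nfin}) for the leading
ends. Consider an arbitrary line $\psi(s)=\psi^0+s\omega$, $s\in\mathbb{R}$, on $\mathbb{T}$. We show that for some
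$s$ the point $\psi(s)$ has no integer components, and one of the following holds:

\smallskip
(I) $\beta_*\ge4$, $\ k_++k_-<0$, $\ \gamma_++\gamma_-\ne0$;

(II) $\beta_*=3$, $\ 0<q_+q_-<4$, $\ q_+q_-\ne1,2$;

(III) $\beta_*=3$, both ends are leading, $q_+=q_-=0$, and
$(\dd q_+/\dd s)(\dd q_-/\dd s)<0$.

\smallskip
The values of $s$ at which $\psi(s)$ has an integer component form a discrete set. They cut the line into
intervals. For a leading end, $k(s)$ is a continuous periodic function with zero mean. On each interval $k(s)$ and
$\gamma(s)$ are polynomials of degrees $\beta_*-1$ and $\beta_*-3$ with positive leading coefficients. So the
contributions of the two ends cannot cancel: the zeros of $k_++k_-$ and of $\gamma_++\gamma_-$ form discrete sets.
A non-negative continuous almost periodic function with zero mean is identically zero. Therefore
\be
k_++k_-<0\quad\mbox{on some interval of values of } s. \label{neg}
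\ee
For $\beta_*\ge4$ this gives (I).

Let $\beta_*=3$. The function $q_+q_-$ is continuous, and on each interval it is a non-constant polynomial. If it
takes a value in $(0,4)$, we obtain (II) after a small change of $s$. Otherwise either $q_+q_-\ge4$ for all $s$, or
$q_+q_-\le0$ for all $s$.

In the first case $q_\pm$ do not vanish and have mean value 2, so they are positive. Then
$k_++k_-=q_++q_--4\ge2\sqrt{q_+q_-}-4\ge0$ for all $s$, which contradicts (\ref{neg}).

In the second case we use the facts that each of $q_\pm$ is positive somewhere and has a discrete set of zeros.
Since $q_+q_-\le0$, each of them takes both signs. In particular, both ends are leading. Let $q_+$ change sign at
$s_0$. Then $q_-$ changes sign at $s_0$ in the opposite direction. For $\beta=3$ the function $G$ is odd and
2-periodic, so $G'$ is even about every integer. Hence neither $\psi_+(s_0)$ nor $\psi_-(s_0)$ is an integer. Near
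$s_0$ the functions $q_\pm$ are then quadratic polynomials that change sign, so their zeros are simple. This is
(III).

In case (III) the origin is hyperbolic on both sides of $s_0$. We shall find an island of double period instead.

\section{Stability islands}\label{islands}

\subsection{Facts from KAM theory}

We use Moser's small twist theorem \cite{Mos} in the following form. Let $\theta(I)$ be a smooth function on a
segment, with $\theta'\ne0$. There are $r$ and $\delta>0$ such that, for all $\alpha\in\mathbb{R}$ and $0<\kappa\le1$,
a smooth map
$$
(\varphi,I)\mapsto\bigl(\varphi+\alpha+\kappa\,(\theta(I)+f_1),\ I+\kappa f_2\bigr),\qquad
\|f_1\|_{C^r}+\|f_2\|_{C^r}<\delta,
$$
has an invariant closed curve going round the annulus, provided that every closed curve going round the annulus meets
its image. The last condition holds if the annulus lies in a disc on which the map is an area-preserving embedding.

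Consider an elliptic fixed point of a smooth area-preserving map. Suppose that for some $l\ge1$ its multipliers are
not roots of unity of order $\le2l+2$. In suitable canonical polar coordinates the map agrees, up to terms of degree
$2l+2$ in the Cartesian coordinates, with its Birkhoff normal form (see \cite{AKN})
$$
(\varphi,I)\mapsto(\varphi+\alpha_0+\alpha_1I+\dots+\alpha_lI^l,\ I).
$$
We call the point a {\it twist point} if $\alpha_l\ne0$ for some such $l$. Let $\alpha_i$ be the first non-zero
coefficient with $i\ge1$. After rescaling of $I$, Moser's theorem applies in every small annulus $\rho\le I\le2\rho$,
with $\kappa=\rho^i$. So a twist point is Lyapunov stable.

\medskip
{\bf Lemma.} Let a sequence of smooth area-preserving maps $\Psi_n$ satisfy one of the following conditions near a
point $O$, with convergence in $C^\infty$.

(i) $\Psi_n\to\Psi$, and $O$ is a twist point of $\Psi$.

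(ii) $\Psi_n=\id+\kappa_n(\sg K+o(1))$ with $\kappa_n\to0^+$. Here $K$ is analytic, $O$ is its non-degenerate centre,
and the frequency of oscillations around $O$ is not constant.

Fix a neighbourhood of $O$. Then for large $n$ the map $\Psi_n$ has an invariant disc in this neighbourhood that
contains a twist point and has area bounded below independently of $n$.

\medskip
{\it Proof.} (i) The fixed point persists. Its multipliers and the coefficient $\alpha_l$ depend continuously on a
finite jet of the map, so it remains a twist point. Fix a small annulus around $O$ in which Moser's theorem applies to
$\Psi$. For large $n$ it applies to $\Psi_n$ in the same annulus. The invariant curve bounds the required disc.

(ii) Let $I,\varphi$ be action-angle variables for $K$, and let $\theta(I)=\theta_0+\theta_1I+\dots$ be the frequency.
It is analytic, $\theta_0\ne0$, and $\theta_l\ne0$ for some $l\ge1$. In a fixed small annulus where $\theta'\ne0$, the
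map is $(\varphi+\kappa_n\theta(I),I)+o(\kappa_n)$. So Moser's theorem gives the disc.

By the implicit function theorem applied to $(\Psi_n-\id)/\kappa_n$, there is a fixed point tending to $O$. Move it to
the origin. The area-preserving $(2l+1)$-jets form a Lie group, whose exponential map is a local diffeomorphism.
Therefore the jet of $\Psi_n$ is the jet of the time $\kappa_n$ map of a polynomial Hamiltonian $K_n$, and $K_n$ tends
to the Taylor polynomial of $K-K(O)$ of degree $2l+2$. Bring $K_n$ to Birkhoff normal form. The coefficients of its
frequency depend continuously on $K_n$, and so tend to $\theta_0,\dots,\theta_l$. The same change of variables
normalizes $\Psi_n$, with $\alpha_i=\kappa_n(\theta_i+o(1))$. Thus $\alpha_0$ is small and non-zero, which excludes the
resonances, and $\alpha_l\ne0$. \hfill$\Box$

\subsection{Islands for $\beta_*<\infty$}\label{favourable}

Let $\psi\in\mathbb{T}$ have no integer components. For $\beta_*\ge4$ we call $\psi$ {\it favourable} if (I) holds. For
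$\beta_*=3$ we call it favourable if $M^0$ or $(M^0)^2$ has a twist point whose successive images under $M_+^0,M_-^0$
stay in $\Delta(\psi)$. In both cases the favourable points form an open set. We show that every line $\psi^0+s\omega$
meets this set. By Section \ref{existence}, only cases (II) and (III) need to be considered.

In case (II) the trace of the linear part $\Gamma$ of $M^0$ lies in $(-2,2)$ and differs from $-1$ and $0$. So there are
no resonances of order $\le4$. By (\ref{M0}),
$$
M^0=\Gamma\circ(\id+\sg Z+O_4),\qquad Z=-\frac14\Bigl[\gamma_+\sigma^4+\gamma_-\bigl((1+k_+)\sigma+w\bigr)^4\Bigr].
$$
There are no quadratic terms in the map. Hence $\alpha_1$ is a non-zero multiple of the mean value of $Z$ over an
invariant ellipse of $\Gamma$. The numbers $\gamma_\pm$ are non-negative and not both zero, so this mean is negative.
Thus the origin is a twist point, and $\psi$ is favourable.

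In case (III) move slightly along the line, so that $q_+=-\lambda$ and $q_-=\mu\lambda+o(\lambda)$. Here $\mu>0$ is fixed
and $\lambda\to0^+$. Put $f_\pm(\sigma)=q_\pm\sigma+\gamma_\pm\sigma^3$. In the variables $X=\sigma$, $Y=\sigma-w$ the
map $-M^0$ is
$$
\bar Y=Y-f_+(X),\qquad \bar X=X+f_-(\bar Y).
$$
The map $M^0$ is odd, so $(M^0)^2=(-M^0)^2$. After division of $X,Y$ by $\sqrt\lambda$ we obtain
$$
(M^0)^2=\id+2\lambda\,(\sg K^0+o(1)),\qquad
K^0=-\frac{X^2}2+\frac{\gamma_+X^4}4+\frac{\mu Y^2}2+\frac{\gamma_-Y^4}4 .
$$
The Hamiltonian $K^0$ has a saddle at the origin, with a figure-eight separatrix. The only critical point inside the
right loop is the non-degenerate centre $(\gamma_+^{-1/2},0)$. The frequency inside this loop is analytic and tends to
zero at the loop, so it is not constant near the centre. By part (ii) of the Lemma, $(M^0)^2$ has a twist point for
small $\lambda$. Its orbit is at distance $O(\sqrt\lambda)$ from the origin, and so lies in $\Delta(\psi)$. Thus these
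points of the line are favourable.

We return to the exact map. Let $\calK$ be a compact set of favourable points. There is $c>0$ such that the following
holds for small $\eps$.

\smallskip
$(*)$ For every admissible $v_r$ with phase vector in $\calK$, the map $M$ or $M^2$ has an invariant disc of
$(\sigma,w)$-area greater than $c$, containing a twist point. The disc and its successive images under $M_+,M_-$ lie in
$|w|<1/4$.

\smallskip
Suppose not. Then there is a sequence of such values $v_r$, with $\eps\to0$ and $c\to0$, for which $(*)$ fails. We may
assume that the phase vectors converge to some $\psi\in\calK$, so that (\ref{half}) holds. If $\beta_*=3$, part (i) of
the Lemma, applied to $M$ or $M^2$, gives a contradiction. If $\beta_*\ge4$, the potential in (\ref{K}) is even and has
a non-zero quartic term by (I). So $\theta_1\ne0$, and part (ii) gives a contradiction.

\subsection{Invariant curves for $\beta_*=\infty$}\label{curves}

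In this case (\ref{half}) shows that, uniformly over admissible values,
$$
M:(\sigma,w)\mapsto(\sigma+2w,\ w)+o(1),\qquad \sigma\in\mathbb{R}/2\Z,\quad |w|\le1/2 .
$$
Let us check the intersection property. By (\ref{nojump}), used for all small $\eps$, the return map is an embedding of
a cylinder $\{t\bmod2,\ 0<v<v_0\}$ that changes $v$ by $o(v)$. So it takes the region between the circle $v=0$ and a
curve going round the cylinder onto the corresponding region for the image curve. These two regions have the same finite
area with respect to $\dd t\wedge\dd h$. Hence the two curves meet.

Moser's theorem now gives an invariant curve in each of the two annuli $1/10\le|w|\le1/5$. These curves bound an
invariant annulus of $(\sigma,w)$-area at least $2/5$. This annulus and its image under $M_+$ lie in $|w|<1/4$.

\section{Number and measure of the islands}\label{distrib}

Let $\beta_*<\infty$. The favourable set is open and meets every line $\psi^0+s\omega$, and $\mathbb{T}$ is compact.
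Hence there are constants $s_1,d_1>0$ and a compact favourable set $\calK$ with the following property. For every
$\psi^0$ there is $s$, $|s|\le s_1$, such that the ball of radius $d_1$ around $\psi^0+s\omega$ lies in $\calK$.

Parametrize the segment $1.2\eps\le v\le1.8\eps$ by $s=v^{2/\beta_*-1}$. The length of the range of $s$ tends to
infinity as $\eps\to0$, and $|\dd s/\dd v|$ varies on it by a bounded factor. By (\ref{Nfin}),
$\dd N/\dd s=\nu(0)+o(1)$ for each leading end. So on every $s$-interval of length $2s_1+2$ the phase vector moves
within $o(1)$ of a line with velocity $\omega$. Therefore every such interval contains a subinterval of fixed positive
length on which the $d_1/2$-neighbourhood of the phase vector lies in $\calK$.

Suppose that there is a non-leading end of finite order. For this end (\ref{Nfin}) shows that $\dd N/\dd s\to\infty$,
and that this derivative varies by a factor $1+o(1)$ on each subinterval. Hence $\dist(N,\Z)\ge1/3$ on at least a
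quarter of each subinterval. In this case we keep only these parts.

Finally, discard the values of $v$ that violate (\ref{regular}). The remaining set $E$ of values of $v$ has measure
greater than $c\eps$. If $\beta_*=\infty$, we simply let $E$ be the set of $v\in[1.2\eps,1.8\eps]$ that satisfy
(\ref{regular}).

Each point of $E$ is within $A\eps^2$ of a resonant value. So at least $c/(2A\eps)$ resonant values are this close to
$E$. By (\ref{Nprop}), a shift of $v$ by $A\eps^2$ changes $\eps^2N_\pm'$ by $o(\sqrt\eps)$. By (\ref{Nfin}), it changes
$N$ by $o(1)$ for an end of finite order. Hence all these resonant values are admissible, and for $\beta_*<\infty$ their
phase vectors lie in $\calK$.

For each of these values take the open disc given by $(*)$, or the open annulus of Section \ref{curves}. The billiard
trajectories through it fill an invariant domain of the phase space, bounded by one or two invariant tori
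respectively. A twist point gives an elliptic, orbitally stable periodic trajectory. In the domain we have $|w|<1/4$ at
every crossing of the channel. By (\ref{vars}) and (\ref{lin}), this implies
$$
\bigl||v|-v_r\bigr|\le C\eps^2,\qquad |u(|v|)-u(v_r)|<1 .
$$
By the first inequality, the part of the domain over the channel lies in $\Pi_\eps$, and $|v|$ varies in it by less than
$C_2\eps^2$. By the second one, the domains for different resonant values are disjoint. Their number is greater than
$C_1^{-1}/\eps$.

It remains to estimate the volume. The Liouville volume is $\dd x\,\dd y\,\dd\vartheta$, where $\vartheta$ is the angle
of the velocity with the vertical. Its flux through an end of the channel is
$|\sin\vartheta\,\dd y\,\dd\vartheta|=|\dd t\,\dd h|$. By (\ref{vars}), the flux through our disc or annulus is greater
than $c\kappa\eps^3$. A trajectory arriving at the section has just crossed the channel, which takes physical time
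$L/|p|\ge L/(2\eps)$. So the part of the domain in $\Pi_\eps$ has volume greater than $c\kappa\eps^2$, with a new
constant $c$. This is of order $\eps^{(\beta_*+1)/2}$ for $\beta_*<\infty$, and of order $\eps^2$ for $\beta_*=\infty$.
The theorem is proved.

Two disjoint invariant open sets exclude both ergodicity and a dense trajectory. Letting $\eps\to0$ in a) gives
infinitely many stable periodic trajectories. For $\beta_*=3$ their islands have total volume greater than
$C_1^{-1}C_3^{-1}\eps$ in $\Pi_\eps$, while $\Pi_\eps$ has volume $O(\eps)$. This proves the corollary.

\end{document}
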